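# Finite-time rupture for the thin-film equation for every mobility exponent $n<2$ in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge1$ and $0<n<2$ we construct smooth, strictly positive solutions of the unforced thin-film equation $h_t+\nabla\cdot(h^n\nabla\Delta h)=0$ that reach zero in finite time. This includes the Hele-Shaw case $n=1$, which is the Wasserstein gradient flow of the Dirichlet energy. The solutions have bounded curvature, and infinitely many rupture rates occur. For $n\ge2$, rupture with bounded curvature is impossible.

## 1. Introduction

On a smooth bounded domain $\Omega\subset\mathbb R^d$ with outer normal $\mathbf n$, consider

$$h_t+\nabla\cdot(h^n\nabla\Delta h)=0\ \text{ in }\Omega,\qquad \partial_{\mathbf n} h=\partial_{\mathbf n}\Delta h=0\ \text{ on }\partial\Omega. \tag{1}$$

For $n=1$ this is the model case of the fourth-order Wasserstein gradient flows of Loibl, Matthes and Zinsl [13], who construct global nonnegative weak solutions on convex domains. There is no maximum principle. A basic question is therefore whether smooth positive data stay positive, or whether the film can *rupture*, so that weak solutions are really needed. For $n=d=1$ this is the question of finite-time pinch-off of a Hele-Shaw neck, raised in 1993 [7, 10].

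**Known results.** The following results concern $d=1$.

- Positivity persists for $n\ge4$ (Bernis and Friedman [3]), and in fact for $n\ge7/2$ [5, 2, 6].
- With forcing through the boundary, Beretta, Bertsch and Dal Passo [2] proved rupture for $n<1/2$. For $n=1$ with pressure forcing, Constantin, Elgindi, Nguyen and Vicol [8] proved pinch-off in finite *or infinite* time.
- For the unforced equation, the best result is due to Hilder and Jansen [11]. They prove rupture for $0<n<1$, for an open class of even data. The separation of scales on which their proof rests fails at $n=1$.
- For $n\ge1$ the evidence for finite-time rupture is numerical or formal [1, 5, 9, 10, 12]. In particular, the asymptotics of King and Bowen [12] predict rupture for $1<n<2$ under increasingly exceptional circumstances.

We prove rupture in the whole range $n<2$, at a single point, in every dimension. Put

$$q=\begin{cases}5/2-n&\text{if } d=1 \text{ and } 3/2<n<2,\\ 1&\text{otherwise.}\end{cases}$$

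**Theorem 1.** *Let $d\ge1$ and $0<n<2$, and let $\Omega$ be the unit ball. For every sufficiently large integer $k$ and all sufficiently small $T>0$, problem (1) has a strictly positive radial solution $h\in C^\infty(\overline\Omega\times[0,T))$ such that*

$$h(x,t)\asymp h(0,t)+|x|^2,\qquad |D^2h|+|h_t|\le C,\qquad h(0,t)\asymp (T-t)^{k/q}.$$

*If $(d,n)=(1,3/2)$, the last relation is replaced by $c(T-t)^{k+1/4}\le h(0,t)\le C(T-t)^{k-1/4}$.*

Here $\asymp$ denotes two-sided bounds with positive constants. The film ruptures at time $T$, exactly at the origin. For $d=1$, reflection gives periodic solutions. For $n\ge1$ the fourth derivatives blow up, because $\Delta^2h(0,t)=-h_t(0,t)/h(0,t)^n$ is not integrable in time.

**Theorem 2.** *Let $n\ge2$ and let $\Omega$ be any smooth bounded domain. If $h$ is a smooth positive solution of (1) on $[0,T)$, $T<\infty$, and $D^2h$ is bounded above, then $\inf h>0$.*

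Thus, in every dimension, **rupture with bounded curvature can occur if and only if $n<2$.** We make no stability claim for the solutions in Theorem 1. We also do not decide whether rupture with unbounded curvature can occur for $n\geq 2$.

**Idea of the proof.** The parabolas $a+|x|^2$ are stationary, and near its minimum such a parabola relaxes on the time scale $a^{2-n}$. If $n<2$ and $a(t)$ vanishes to high order, this time scale is much shorter than $T-t$. We show that a single energy estimate for a high *time* derivative then controls the solution, and makes the $k$-th derivative of $a^q$ nearly constant. A fixed point argument selects data for which all lower derivatives of $a^q$ vanish at time $T$. No spectral analysis is needed.

The parabolic neck and the hierarchy of rates come from the formal literature [5, 4, 12]. Topological selection of data and high-order energy estimates are familiar from blow-up theory [14, 15]. The lift to dimension $d+2$ used below is the averaged-mass transformation known from the radial Keller–Segel system.

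## 2. Reduction and notation

### 2.1 A non-divergence equation

Let $D=d+2$ and $\beta=4-2n>0$. Until Section 7, $B$ is the unit ball of $\mathbb R^D$, $\Delta$ is the Laplacian of $\mathbb R^D$, and $\|\cdot\|$ is the norm of $L^2(B)$. Radial functions are identified with functions of $r$.

Set $\mathcal HU=dU+rU_r$. Then $(\mathcal HU)_r=r\Delta U$, and the divergence in $\mathbb R^d$ of $x\,g(|x|)$ is $\mathcal Hg$. Consequently $h=\mathcal HU$ solves (1) whenever $U$ is a smooth radial solution of

$$U_t+h^n\Delta^2U=0\ \text{ in }B,\qquad U_t=\Delta U=0\ \text{ on }\partial B. \tag{2}$$

An *admissible datum* is a smooth radial $h_0>0$ that is constant near $r=1$. The corresponding datum for (2) is $U_0(r)=\int_0^1h_0(\sigma r)\sigma^{d-1}d\sigma$. It is harmonic near $\partial B$, so all compatibility conditions hold.

We use two standard consequences of the Schauder and $L^p$ theory for uniformly parabolic equations [16].

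**(L1)** An admissible datum generates a unique maximal smooth solution of (2) with $h>0$. This solution is radial. On compact intervals of existence it depends continuously on the datum in $C^\infty$. It continues past any time up to which $h$ is bounded away from zero and Lipschitz in space and time.

**(L2)** Let $b$ be Lipschitz and bounded between positive constants. If $v\in W^{4,1}_\infty$ solves $v_t+b\Delta^2v=g$ in $B_2\times(-1,0]$, then
$$\|v(\cdot,0)\|_{C^1(B_1)}\le C(\|v\|_{L^2}+\|g\|_{L^\infty}),$$
where $C$ depends only on $D$ and the bounds for $b$.

We shift time to $-T\le t<0$ and write

$$\tau=-t,\quad a(t)=h(0,t),\quad A=a^q,\quad \lambda=\sqrt a,\quad R=(\lambda^2+r^2)^{1/2},\quad Z_j=\partial_t^jU .$$

We will always have $\lambda\le1$. For a radial function $Z$, put $[Z]=|Z|+r|Z_r|$ and $\widetilde Z=Z-Z(0)$.

### 2.2 Parameters

There are three cases.

- **Case I:** $2n<D$. This covers all $d\ge2$, and $d=1$ with $n<3/2$.
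- **Case II:** $d=1$ and $3/2<n<2$. Here $\beta<1$ and $2q=1+\beta$.
- **Case III:** $d=1$ and $n=3/2$. Here $\beta=1$.

A reader interested only in $n=1$ needs only Case I. We use parameters $\nu,N,\eta,G_0$ and the exponents

$$s_j=2-j\nu .$$

In Cases I and II, set $\nu=2q/k$ and $G_0=1$. For large $k$ we have $\nu<\min\{1,\beta\}$, and there is an integer $N$ with

$$\max\{2q,\,D/2\}<N\nu<(N+1)\nu<\min\{D,\,(D+\beta)/2\}. \tag{3}$$

Indeed, in both cases the left end is strictly smaller than the right end. Note that $N>k$. In Case I, $s_k=0$. In Case II, $s_k=1-\beta$ and $s_N>0$.

In Case III, take $k\ge29$, $\nu=2/(k+\frac14)$, $N=k$ and $G_0=T^{1/4}$. Again $s_N>0$. In this case $\nu,N,\eta$ will be reset in Section 5.2.

In all cases, fix $0<\eta<\min\{\nu,\beta-\nu\}$ with $s_j+\eta\notin\mathbb Z$ for $0\le j\le N$. In Cases I and II we also require $s_N+\eta<2-D/2$, which (3) allows. All constants may depend on $d,n,k,N,\eta$.

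### 2.3 Time derivatives

Differentiating (2) gives

$$\Delta^2Z_j=f_j:=-\partial_t^j(h^{-n}U_t). \tag{4}$$

The function $f_j$ is a linear combination of the terms

$$h^{-n-l}Z_{j_0}\,\mathcal HZ_{j_1}\cdots\mathcal HZ_{j_l},\qquad j_i\ge1,\quad j_0+\dots+j_l=j+1. \tag{5}$$

The only term that contains $Z_{j+1}$ is $-h^{-n}Z_{j+1}$. Hence

$$\partial_tZ_j+h^n\Delta^2Z_j=F_j,$$

where $h^{-n}F_j$ consists of the terms (5) with $l\ge1$. For $j\ge1$ we have $Z_j=\Delta Z_j=0$ on $\partial B$. Multiplying by $h^{-n}Z_{j+1}$ and using Young's inequality yields

$$\frac{d}{dt}\|\Delta Z_j\|^2+\int_Bh^{-n}Z_{j+1}^2\le\int_Bh^{-n}F_j^2 . \tag{6}$$

A *jet* is any tuple $(Z_0,\dots,Z_N)$ of $C^1$ functions of $r$ with $h:=\mathcal HZ_0>0$. For a jet we define $f_j$, $j<N$, by the same combination of the terms (5), and set

$$\Theta_j(r)=\int_0^rf_j\,\rho^{D-1}d\rho,\qquad a_j=dZ_j(0),\qquad \lambda=\sqrt{a_0}.$$

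We write $A_j$ for the $j$-th derivative of $a^q$, computed by the chain rule with $a^{(i)}=a_i$. For $\sigma>0$, bounds $|A_i|\le CA_0\sigma^{-i}$ for $i\le j$ imply $|a_j|\le C'a_0\sigma^{-j}$.

Our basic bound on a jet is

$$K^{-1}R^2\le h\le KR^2,\qquad [Z_j]\le KR^{s_j}\quad(1\le j\le N). \tag{$B_K$}$$

By (5), it implies

$$|f_j|\le C_KR^{s_{j+1}-2n}=C_KR^{s_j-4+(\beta-\nu)}\quad(j<N),\qquad |F_N|\le C_KR^{s_{N+1}}. \tag{7}$$

The gain $\beta-\nu>0$ in (7) drives the proof.

## 3. Two lemmas

**Lemma 3.** *Let $0<\lambda\le r_0\le1$, $s>2-D$ and $s\notin\mathbb Z$. Let $Z$ be a radial solution of $\Delta^2Z=f$ in the ball $r\le r_0$, with $f$ continuous. Suppose that*

$$|f|\le MR^{s-4},\qquad \Big|\int_0^{r_0}f\rho^{D-1}d\rho\Big|\le Mr_0^{s+D-4}.$$

*Then, with $C=C(s,D)$, we have $|(\Delta Z)_r|\le CMR^{s-3}$. Moreover:*

*(a) If $s>2$, then $|\Delta Z-\Delta Z(0)|\le CMR^{s-2}$. If also $Z(0)=\Delta Z(0)=0$, then $[Z]\le CMR^s$.*

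*(b) If $s<2$ and $\Delta Z(r_0)=0$, then $|\Delta Z|\le CMR^{s-2}$. In addition, $[\widetilde Z]\le CMR^s$ if $s>0$, and $[Z-Z(r_0)]\le CMR^s$ if $s<0$.*

*Proof.* Let $\Theta(r)=\int_0^rf\rho^{D-1}d\rho=r^{D-1}(\Delta Z)_r$. For $r\le\lambda$ we have $|\Theta|\le CMr^D\lambda^{s-4}$. For $r\ge\lambda$ we have $|\Theta|\le CMr^{s+D-4}$: integrate from $0$ if $s+D>4$, and from $r_0$ otherwise. This proves the first bound.

Integrating that bound from $0$ in case (a), and from $r_0$ in case (b), gives the bounds on $\Delta Z$. If $|\Delta Z|\le CMR^{s-2}$, then $r^{D-1}Z_r=\int_0^r\Delta Z\,\rho^{D-1}d\rho$ and $s+D>2$ give $|Z_r|\le CMR^{s-1}$. Integrate once more, from $0$ if $s>0$ and from $r_0$ if $s<0$. ∎

The same formula for $Z_r$ and the Cauchy–Schwarz inequality give, for smooth radial $Z$ on $\overline B$,

$$r|Z_r|\le Cr^{2-D/2}\|\Delta Z\|,\qquad\text{and}\qquad [\widetilde Z]\le Cr^{1/2}\|\Delta Z\|\ \text{ if }D=3. \tag{8}$$

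The next lemma explains the exponent $q$ in Case II.

**Lemma 4.** *In Case II, let $c_n=q^{-1}\int_0^\infty\xi^2(1+\xi^2)^{-n}d\xi$. Suppose that a jet on $[0,r_1]$, where $\lambda\le r_1\le1$, satisfies*

$$|h-R^2|\le\delta R^2,\qquad |a_j|\le M\lambda^{s_j},\qquad[\widetilde Z_j]\le MR^{s_j+\eta}\qquad(1\le j\le N),$$

*with $\delta\le1/2$. Then, for $k\le j\le N$,*

$$|\Theta_{j-1}(r_1)+c_nA_j|\le C_M\big(r_1^\eta+\delta+(\lambda/r_1)^{1-\beta}\big)\lambda^{-(j-k)\nu}.$$

*Proof.* Here $d=1$, $s_i>0$ for all $i\le N$, and $s_j+3-2n=-(j-k)\nu$. We modify $-f_{j-1}$ in two steps.

First replace each factor $Z_i$ or $\mathcal HZ_i$ in (5) by its value $a_i$ at the origin. The error is at most $CR^{s_j-2n+\eta}$. Its integral against $r^2dr$ over $[0,r_1]$ is at most $Cr_1^\eta\lambda^{-(j-k)\nu}$.

Next replace $h$ by $R^2$. The error is at most $C\delta\lambda^{s_j}R^{-2n}$. Since $2n>3$, its integral is at most $C\delta\lambda^{-(j-k)\nu}$.

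What remains is the formal derivative $\partial_t^{j-1}\big(a'(a+r^2)^{-n}\big)$, which is bounded by $C\lambda^{s_j}R^{-2n}$. Extending its integral to $[0,\infty)$ costs at most $C(\lambda/r_1)^{1-\beta}\lambda^{-(j-k)\nu}$. Finally, $\int_0^\infty a'(a+r^2)^{-n}r^2dr=c_n(a^q)'$. ∎

## 4. Initial data

Let $Q=[-\delta_0,\delta_0]^k$, where $\delta_0=2^{-k}/(4k)$. For $p=(p_0,\dots,p_{k-1})\in Q$, put

$$P_0(t)=G_0\Big(\tau^k+\sum_{i<k}p_iT^{k-i}\tau^i\Big).$$

**Proposition 5.** *There is $K_0\ge1$ such that for all small $T$ there exist:*

- *a nonempty closed convex subset $\mathcal X$ of a Banach space;*
- *a continuous map $\Phi:Q\times\mathcal X\to\mathcal X$ with relatively compact range;*
- *for each point of the compact set $\mathcal D=\{(p,X):\Phi(p,X)=X\}$, an admissible datum, depending continuously on $(p,X)$ in $C^\infty$.*

*At time $-T$, the corresponding solutions of (2) have the following properties.*

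1. *$A^{(j)}=P_0^{(j)}$ for $0\le j\le k$, and $\Delta U=2$ at $r=0$.*
2. *$(B_{K_0})$ holds, and $\|\Delta Z_N\|\le K_0$.*
3. *In Case I, $Z_N=0$ for $r\le1/K_0$. In Case III, $\|\Delta Z_{k-1}\|\le K_0$.*

*Proof.* We solve the equations (4), $j<N$, on a small ball $r\le r_0$. We choose first $r_0$ small and then $T$ small. In Steps 1 and 2, constants are independent of both.

**Step 1: the set $\mathcal X$.** Let $R_0=(T^{2/\nu}+r^2)^{1/2}$. An element $X\in\mathcal X$ consists of functions $V_0,\dots,V_{N-1}\in C^1[0,r_0]$ with

$$[V_j]\le R_0^{s_j+\eta},\qquad V_j(0)=0\ \text{ if }s_j\ge0.$$

In Case II it also contains numbers $A_j$, $k<j\le N$, with $|A_j|\le T^{k-j}$.

Given $(p,X)$, put $A_j=P_0^{(j)}(-T)$ for $j\le k$. In Case I put $A_j=0$ for $j>k$. Define $a_0,\dots,a_N$ by the chain rule from $a=A^{1/q}$. Then $\lambda\asymp T^{1/\nu}$, $R\asymp R_0$ and $|a_j|\le C\lambda^{s_j}$. Also $a_j=0$ if $s_j<0$. Define the jet

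$$Z_0=\frac{a_0}d+\frac{r^2}D+V_0,\qquad Z_j=\frac{a_j}d+V_j\quad(0<j<N),\qquad Z_N=\frac{a_N}d .$$

We have $|h-R^2|=|\mathcal HV_0|\le Cr_0^\eta R^2$, so the jet satisfies $(B_C)$. By (7),

$$|f_j|\le MR^{s_j+\eta-4},\qquad M=Cr_0^{\beta-\nu-\eta}.$$

**Step 2: the map $\Phi$.** To apply Lemma 3 with $s=s_j+\eta$ and this $M$, we need

$$|\Theta_j(r_0)|\le Cr_0^{\gamma_j},\qquad\gamma_j:=s_{j+1}-2n+D. \tag{9}$$

If $\gamma_j>0$, this follows by integrating (7). In Case I, (3) gives $\gamma_j>D/2-n>0$. In Case III, $\gamma_j=s_{j+1}>0$. In Case II, $\gamma_j=(k-1-j)\nu$, so (9) holds for $j<k-1$. It also holds for $j=k-1$, by Lemma 4. In all these situations put $f_j^*=f_j$.

There remain the indices $k\le j<N$ in Case II. Fix a continuous $\psi$ supported in $[0,1]$ with $\int\psi(\xi)\xi^2d\xi=1$, and put

$$f_j^*=f_j-\Theta_j(r_0)\lambda^{-3}\psi(r/\lambda),\qquad A_{j+1}^*=A_{j+1}+\Theta_j(r_0)/c_n .$$

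Integrating (7) gives $|\Theta_j(r_0)|\le C\lambda^{\gamma_j}$. So $f_j^*$ also obeys (7), and it has integral zero. Lemma 4 gives $|A_{j+1}^*|\le T^{k-j-1}$ when $r_0$ and then $T$ are small.

Now let $V_j^*$ be the radial solution of $\Delta^2V_j^*=f_j^*$ in the ball $r\le r_0$, normalized as follows:

- for $j=0$: $V_0^*(0)=\Delta V_0^*(0)=0$;
- for $j\ge1$ with $s_j\ge0$: $V_j^*(0)=\Delta V_j^*(r_0)=0$;
- for $s_j<0$: $V_j^*(r_0)=\Delta V_j^*(r_0)=0$.

Since $\eta<\nu$, these are the cases $s>2$, $0<s<2$ and $s<0$ of Lemma 3. That lemma gives $[V_j^*]\le CMR_0^{s_j+\eta}$, and $CM\le1$ for small $r_0$. So the starred quantities define an element $\Phi(p,X)\in\mathcal X$. The map $\Phi$ is continuous. For fixed $T$ the $f_j^*$ are uniformly bounded, so its range is relatively compact. Hence $\mathcal D$ is compact.

**Step 3: the data.** From now on $r_0$ is fixed. At a point of $\mathcal D$ we have $f_j^*=f_j$ for all $j$, because in Case II the identity $A^*_{j+1}=A_{j+1}$ forces $\Theta_j(r_0)=0$. Thus $\Delta^2Z_j=f_j$ for all $j<N$.

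By elliptic bootstrapping, the $Z_j$ are smooth. For fixed $T$ they are bounded in every $C^m$, uniformly on $\mathcal D$. They therefore depend continuously on $(p,X)$ in $C^\infty$. On $[r_0/4,r_0]$ the equations form a regular system of ODEs, so there the $C^m$ bounds are also uniform in $T$.

Take a smooth cutoff $0\le\chi\le1$ that equals $1$ for $r\le r_0/2$ and $0$ for $r\ge3r_0/4$. Set

$$h_0=\chi\,\mathcal HZ_0+1-\chi .$$

This datum is admissible, and $U_0=Z_0$ for $r\le r_0/2$. Equation (4) determines $Z_{j+1}$ locally from $Z_0,\dots,Z_j$. Hence the time derivatives of the solution at $t=-T$ coincide with our jet for $r<r_0/2$. For $r\ge r_0/4$ they are bounded in every $C^m$ and $h_0\ge c>0$, uniformly in $T$.

This proves everything except the assertion on Case III. There $|f_{k-1}|\le CR^{-3}$, and $\Theta_{k-1}(r_0)$ is bounded. Lemma 3(b) with $s=3/4$ gives $|\Delta Z_{k-1}|\le CR^{-5/4}$ near the origin, which is bounded in $L^2(B)$. ∎

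## 5. The a priori estimate

Consider a solution whose datum comes from $\mathcal D$. Put

$$\tau_m=2^{-m}T,\qquad t_m=-\tau_m,\qquad G(t)=\frac{(-1)^k}{k!}A^{(k)}(t),\qquad G_m=G(t_m).$$

If $G_m>0$, write the Taylor polynomial of $A$ of degree $k$ at $t_m$ as

$$P_m(t)=G_m\Big(\tau^k+\sum_{i<k}p^m_i\,\tau_m^{k-i}\tau^i\Big).$$

This defines $p^m\in\mathbb R^k$. For $m=0$ the notation agrees with Section 4, and $p^0=p$.

Suppose that the solution exists on $[-T,t_*]$, where $-T<t_*<0$. We call it *$\varepsilon$-trapped up to $t_*$* if, whenever $t_m<t_*$,

$$G_m>0,\qquad p^m\in Q,\qquad |G(t)/G_m-1|\le\varepsilon\quad\text{for }t_m\le t\le\min\{t_{m+1},t_*\}.$$

In Cases I and II we also require $|G-1|\le\varepsilon$ on $[-T,t_*]$.

On each of these intervals, Taylor's formula gives

$$|(A-P_m)^{(j)}|\le k!\,\varepsilon\,G_m\tau_m^{k-j}\qquad(0\le j\le k). \tag{10}$$

Also $P_m\ge\frac34G_m\tau^k$ there, by the choice of $\delta_0$. So there is $\varepsilon_0=\varepsilon_0(k)\le1/10$ such that for $\varepsilon\le\varepsilon_0$ every $\varepsilon$-trapped solution satisfies

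$$A\asymp G\tau^k,\qquad |A^{(j)}|\le CA\tau^{-j}\quad(j\le k), \tag{11}$$

with constants depending only on $k$.

**Proposition 6.** *Let $0<\varepsilon\le\varepsilon_0$ and let $T$ be sufficiently small. A solution that is $\varepsilon$-trapped up to $t_*$ is $\varepsilon/2$-trapped up to $t_*$. It also satisfies*

$$h\asymp R^2,\qquad |D^2h|+|h_t|\le C \tag{12}$$

*on $[-T,t_*]$, with constants independent of $t_*$.*

In the proof we choose first a large $K$, then a small $r_1$, and then a small $T$. Constants $C$ may depend on $K$, but not on $r_1$, $T$, $t_*$ or the datum. The symbol $o(1)$ denotes a quantity that tends to zero as $T\to0$, uniformly for fixed $K$ and $r_1$.

### 5.1 Proof in Cases I and II

By (11), $\lambda^\nu\asymp\tau$. Assume $(B_K)$ on an interval $[-T,t']$ with $t'\le t_*$. We show that $(B_{K/2})$ holds there. By continuity, $(B_K)$ then holds up to $t_*$.

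**Step 1: energy.** By (7) and (3),

$$\int_Bh^{-n}F_N^2\le C\int_0^1R^{\,D+\beta-2(N+1)\nu-1}dr\le C.$$

Since $h\le C$, inequality (6) gives

$$\|\Delta Z_N(t)\|^2+\int_{-T}^t\|Z_{N+1}\|^2\le C. \tag{13}$$

Thus $Z_N(t)-Z_N(-T)$ is bounded in $H^2$ and is $O(T^{1/2})$ in $L^2$. By one-dimensional interpolation,

$$\|Z_N(t)-Z_N(-T)\|_{C^1[r_1,1]}=o(1). \tag{14}$$

**Step 2: lower derivatives.** Let $j<N$. On $[r_1,1]$, both $Z_j$ and $\Delta^2Z_j$ are bounded by a constant $C(r_1)$. For $j=0$, recall that $U$ is a weighted average of $h$. It follows by interpolation that $Z_j$ is bounded in $C^4[r_1,1]$. The derivative $\partial_tZ_j=Z_{j+1}$ is bounded there as well, so

$$\|Z_j(t)\|_{C^4[r_1,1]}\le C(r_1),\qquad\|Z_j(t)-Z_j(-T)\|_{C^3[r_1,1]}=o(1). \tag{15}$$

The first bound, used on $[\frac12,1]$, shows that $\Theta_j(1)=(\Delta Z_j)_r(1)$ is bounded by $C$. Apply Lemma 3 with $r_0=1$ and $s=s_j+\eta$, using (7) and the boundary conditions. For $j=0$ we get

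$$|(\Delta U)_r|\le CR^{\eta-1},\qquad|\Delta U-\Delta U(0)|\le CR^\eta,\qquad|\Delta U|\le C. \tag{16}$$

For $1\le j<N$ we get

$$[\widetilde Z_j]\le CR^{s_j+\eta}\ \text{ if }s_j\ge0,\qquad [Z_j]\le CR^{s_j+\eta}\ \text{ if }s_j<0. \tag{17}$$

**Step 3: (17) also holds for $j=N$.** Put $s=s_N+\eta<2-D/2$. If $D=3$, the claim follows from (8), (13) and $Z_N(1)=0$.

Let $D\ge4$. Then we are in Case I, and $-D/2<s<0$ by (3). From (8), (13) and $Z_N(1)=0$ we obtain $[Z_N]\le Cr^s$. This is the claim for $r\ge\lambda$.

For $r\le\lambda$, fix a time $\bar t$, let $\bar\lambda=\lambda(\bar t)$, and set

$$v(y,\sigma)=\bar\lambda^{-s}Z_N(\bar\lambda y,\ \bar t+\bar\lambda^\beta\sigma),\qquad |y|<2,\quad-1<\sigma\le0.$$

If this cylinder reaches times before $-T$, extend $Z_N$ and $F_N$ by zero and extend $h$ constantly in time. By Proposition 5(3), the equation for $Z_N$ remains valid.

Since $\beta>\nu$, we have $\bar\lambda^\beta\le|\bar t|$. So $R\asymp\bar\lambda$ on the cylinder, and

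$$v_\sigma+(h/\bar\lambda^2)^n\Delta_y^2v=\bar\lambda^{\beta-s}F_N=O(\bar\lambda^{\beta-\nu-\eta}).$$

The coefficient lies between positive constants. It is uniformly Lipschitz in $(y,\sigma)$, because $|h_r|=r|\Delta U|\le Cr$ and $|h_t|\le CR^{2-\nu}$. Moreover $|v|\le C|y|^s$, so $v$ is bounded in $L^2$. By (L2), $[Z_N]\le C\bar\lambda^s$ for $r\le\bar\lambda$ at time $\bar t$. This proves the claim.

**Step 4: improving $(B_K)$.** On $[r_1,1]$, estimates (14) and (15) and the initial bounds give $(B_{2K_0})$ for small $T$.

Now consider $[0,r_1]$. We may assume $\lambda\le r_1$. Use (16) at the times $t$ and $-T$, (15) at $r=r_1$, and $\Delta U(0,-T)=2$. This gives $|\Delta U-2|\le Cr_1^\eta+o(1)$. Since $h_r=r\Delta U$, we obtain

$$|h-R^2|\le(Cr_1^\eta+o(1))R^2\qquad(r\le r_1). \tag{18}$$

We claim that there is a constant $C_1$, *independent of $K$*, such that

$$|a^{(j)}|\le C_1\lambda^{s_j}\qquad\text{whenever }1\le j\le N\text{ and }s_j\ge0. \tag{19}$$

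For $j\le k$ this follows from (11), which settles Case I. In Case II, Lemma 4 applies by $(B_K)$, (17) and (18). It gives

$$|c_nA^{(j)}+\Theta_{j-1}(r_1)|\le(Cr_1^\eta+o(1))\lambda^{-(j-k)\nu}\qquad(k\le j\le N). \tag{20}$$

By (15), $|\Theta_{j-1}(r_1)|\le C(r_1)$. So $|A^{(j)}|\le\lambda^{-(j-k)\nu}$ for $k<j\le N$, once $r_1$ and then $T$ are small. Together with (11) and the chain rule, this proves (19).

By (17) and (19), $[Z_j]\le(C_1+Cr_1^\eta)R^{s_j}$ on $[0,r_1]$. Choose $K=4(K_0+C_1+1)$. For small $r_1$ and $T$, this bound and (18) give $(B_{K/2})$.

All the estimates above therefore hold up to $t_*$. The bounds (12) follow from $(B_K)$, (16) and $h_r=r\Delta U$.

**Step 5: improving the trapping.** In Case I, (17) gives

$$A^{(k)}(t)=dZ_k(0,t)=dZ_k(r_1,t)+O(r_1^\eta).$$

In Case II, (20) gives

$$c_nA^{(k)}(t)=-r_1^2(\Delta Z_{k-1})_r(r_1,t)+O(r_1^\eta)+o(1).$$

In both cases, (15) yields $|G(t)-G(-T)|\le Cr_1^\eta+o(1)$. Hence $|G-1|\le\varepsilon/8$ for small $r_1$ and $T$, and the solution is $\varepsilon/2$-trapped. ∎

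### 5.2 Proof in Case III

Here $D=3$, $\beta=1$ and $A=a$. No $N$ satisfies (3). We use instead that $\int_Bh^{-n}$ diverges logarithmically as $a\to0$.

On each dyadic interval, $G$ changes by a factor between $2^{-1/4}$ and $2^{1/4}$. Since $G_0=T^{1/4}$, we get

$$c\tau^{1/4}\le G(t)\le C\tau^{-1/4},\qquad G(\sigma)\le CG(t)\,(|\sigma|/\tau)^{1/4}\quad(-T\le\sigma\le t), \tag{21}$$

with absolute constants. By (11), $a\le\tau^{k-1}$ for small $T$.

We now reset the parameters to

$$\nu=\frac2{k-1},\qquad N=k-1,\qquad \tfrac14<\eta<\tfrac12,\qquad s_j+\eta\notin\mathbb Z\quad(j\le N).$$

Then $\nu+\eta<\beta$. The exponents $s_j$ have not increased, so $(B_{K_0})$ still holds initially after enlarging $K_0$. Since $\lambda^\nu\le\tau$, (11) gives (19) with $C_1$ independent of $K$.

Take $K=4(K_0+C_1+1)$. Assume that $(B_K)$ and $\|\Delta Z_{k-1}\|\le K$ hold on $[-T,t']$. We improve both bounds.

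**Pointwise bounds.** Step 2 of Section 5.1 gives (15) and (16). Lemma 3 also gives $[\widetilde Z_j]\le CR^{\min\{2,\,s_j+\eta\}}$ for $1\le j\le k-2$. For $j=k-1$ the same bound follows from (8). Since $\eta>1/4$, we obtain

$$[\widetilde Z_j]\le CR^{2-j\nu'}\quad(1\le j<k),\qquad\nu':=\frac7{4(k-1)}<\nu. \tag{22}$$

Let $\omega=\tau^{-1}(\lambda/R)^{2/k}+R^{-\nu'}$ and $E=\|\Delta Z_k\|$. By (11), $|a^{(j)}|\le C\lambda^2\tau^{-j}\le CR^2\omega^j$ for $j\le k$. Therefore, by (22) and (8),

$$[Z_j]\le CR^2\omega^j\quad(1\le j<k),\qquad[Z_k]\le CR^2\omega^k+Cr^{1/2}E.$$

In $F_k$, a factor of order $k$ occurs only together with a single factor of order $1$. Also $(k+1)\nu'\le15/8$, since $k\ge29$. Hence

$$|F_k|\le CR^2\omega^{k+1}+CR^{1/2-\nu}E\le C\Big(\frac G\tau\Big(\frac\lambda R\Big)^{2/k}+R^{1/8}+R^{1/2-\nu}E\Big).$$

**Energy.** Since $h^{-3/2}r^2\le C/R$, we get $\int_Bh^{-n}F_k^2\le C(G^2\tau^{-2}+1+E^2)$. Initially $E\le K_0$, by Proposition 5(2). Now (6), Gronwall's inequality and (21) give

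$$E(t)^2+\int_{-T}^t\!\int_Bh^{-n}Z_{k+1}^2\le C\,\frac{G(t)^2}\tau . \tag{23}$$

In particular $E\le C\tau^{-3/4}$, so

$$\|\Delta Z_{k-1}(t)-\Delta Z_{k-1}(-T)\|\le CT^{1/4}.$$

This gives $\|\Delta Z_{k-1}\|\le K/2$, and it also gives (14). Step 4 of Section 5.1, with (22) in place of (17), now yields $(B_{K/2})$. So all these estimates, and hence (12), hold up to $t_*$.

**Trapping.** Let $t_m\le t\le\min\{t_{m+1},t_*\}$, and put $Y=Z_k(t)-Z_k(t_m)$. On this time interval $\lambda\le\tau_m^3$, so $h\le Cr^2$ for $r\ge\tau_m^3$. By the Cauchy–Schwarz inequality in time and (23),

$$\int_{\tau_m^3}^{\tau_m^2}Y^2\,\frac{dr}r\le C\tau_m\int_{t_m}^t\!\int_Bh^{-n}Z_{k+1}^2\le CG_m^2 .$$

So $|Y(r)|\le CG_m|\log\tau_m|^{-1/2}$ at some $r\le\tau_m^2$. At this $r$, (8) and (23) give $|Y(r)-Y(0)|\le CG_m\tau_m^{1/2}$. Therefore

$$k!\,|G(t)-G_m|=|Y(0)|\le CG_m|\log T|^{-1/2}.$$

For small $T$ the solution is $\varepsilon/2$-trapped. ∎

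## 6. Proof of Theorem 1

Fix a small $\varepsilon\le\varepsilon_0$, depending only on $k$, and take $T$ as in Propositions 5 and 6. Let $\mathcal D_m\subset\mathcal D$ be the set of points whose solution exists up to $t_m$ and has $p^0,\dots,p^m\in Q$. Thus $\mathcal D_0=\mathcal D$.

Each solution from $\mathcal D_m$ exists and is $\varepsilon/2$-trapped up to $t_{m+1}$. This follows by induction on $m$ and a continuity argument on $[t_m,t_{m+1}]$. Indeed, as long as the solution is $\varepsilon$-trapped, Proposition 6 improves the trapping, and (12) with (L1) allows us to continue the solution. It follows that $p^{m+1}$ is continuous on $\mathcal D_m$, and by induction that every $\mathcal D_m$ is compact.

The difference $P_{m+1}-P_m$ is the Taylor polynomial of $A-P_m$ at $t_{m+1}$. By (10), its coefficient of $\tau^i$ is $O(\varepsilon G_m\tau_m^{k-i})$. Hence, on $\mathcal D_m$,

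$$p^{m+1}=\Lambda p^m+e_m,\qquad\Lambda=\operatorname{diag}(2^{k-i})_{0\le i<k},\qquad|e_m|_\infty\le C(k)\,\varepsilon .$$

We choose $\varepsilon$ so that $C(k)\varepsilon\le\delta_0$. By Tietze's theorem, each $e_m$ extends to a continuous map $Q\times\mathcal X\to Q$. Define

$$\Psi(p,X)=\Big(-\sum_{m\ge0}\Lambda^{-m-1}e_m(p,X),\ \ \Phi(p,X)\Big).$$

Since $|\Lambda^{-1}|_\infty\le1/2$, this is a continuous self-map of $Q\times\mathcal X$ with relatively compact range. By Schauder's theorem it has a fixed point $(p,X)$, and this point lies in $\mathcal D_0$. If it lies in $\mathcal D_m$, then

$$p^{m+1}=\Lambda^{m+1}p+\sum_{l\le m}\Lambda^{m-l}e_l=-\sum_{l>m}\Lambda^{m-l}e_l\in Q,$$

so it lies in $\mathcal D_{m+1}$.

The corresponding solution is therefore smooth, positive and trapped on all of $[-T,0)$, and it satisfies (12). In Cases I and II, (11) gives $a\asymp\tau^{k/q}$. In Case III, (11) and (21) give $c\tau^{k+1/4}\le a\le C\tau^{k-1/4}$. Shifting time by $T$ proves Theorem 1. ∎

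## 7. Proof of Theorem 2

We return to $\Omega\subset\mathbb R^d$. Suppose that $D^2h\le K\,\mathrm{Id}$ with $K>0$. We first show that

$$|\nabla h|^2\le2Kh. \tag{24}$$

Fix $t$. By the Neumann condition, the flow $\dot x=-\nabla h(x,t)$ stays in $\overline\Omega$. Along a trajectory, the derivative of $2Kh-|\nabla h|^2$ is

$$-2K|\nabla h|^2+2D^2h(\nabla h,\nabla h)\le0.$$

Since $h$ is bounded below, $|\nabla h|$ tends to zero along a sequence of flow times tending to infinity. So the nonincreasing quantity $2Kh-|\nabla h|^2$ has a nonnegative limit. This proves (24).

Thus $\sqrt h$ is uniformly Lipschitz in space. By conservation of mass, $h$ is bounded. Two integrations by parts give

$$\frac d{dt}\int_\Omega h^{-d}=-d(d+1)\int_\Omega\Big(h^{n-d-2}(\Delta h)^2+(n-d-2)h^{n-d-3}|\nabla h|^2\Delta h\Big).$$

By Young's inequality, (24) and $n\ge2$, the right side is at most

$$C\int_\Omega h^{n-d-4}|\nabla h|^4\le C\int_\Omega h^{n-2}h^{-d}\le C\int_\Omega h^{-d}.$$

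So $\int_\Omega h^{-d}$ is bounded on $[0,T)$. Let $\mu=\min h(\cdot,t)$ be attained at $x_0$. Then $h\le2\mu+C|x-x_0|^2$, so $\int_\Omega h^{-d}\ge c\mu^{-d/2}$. Hence $\mu$ is bounded away from zero. ∎
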